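\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}\ }
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Whit}{\on{Whit}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\LS}{\on{LS}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Av}{\on{Av}}
\newcommand{\ord}{\on{ord}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\FM}{\text{-}\mathrm{FactMod}}
\newcommand{\ch}{\overset{\mathrm{ch}}{\otimes}}
\newcommand{\ux}{{\underline{x}}}
\newcommand{\oX}{\mathring{X}}
\newcommand{\cn}{\check{\mathfrak{n}}}
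\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tZ}{\widetilde{\mathcal{Z}}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sW}{\mathsf{W}}

\begin{document}

\title{Whittaker models of parabolically induced loop group categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Whittaker model of a parabolically induced categorical representation of a loop group, for any parabolic and with arbitrary ramification. It is the category of factorization modules for the Chevalley complex of the dual nilradical in the Whittaker model of the inducing category. The equivalence holds over the Ran space.

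For a Borel subgroup, we deduce a form of the principal series conjecture of local geometric Langlands, in families of irregular characters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Framework}
Let $G$ be a connected reductive group, with simply connected derived subgroup, over an algebraically closed field $k$ of characteristic zero. Let $P=MN_P$ be a standard parabolic. We write $\fL G$ for the loop group and $\Whit(-)$ for invariants under $\fL N^-$ against a non-degenerate character.

\subsubsection{}
The local counterpart of geometric Eisenstein series is parabolic induction. It sends a category $\sC$ acted on by $\fL M$ to
\[
\on{Ind}_P^G(\sC):=(D(\fL G)\otimes\sC)^{\fL P}.
\]
In local geometric Langlands, $\Whit(\sC)$ is expected to live over the stack $\LS_{\check M}$ of local systems on the punctured disc, and induction is expected to correspond to pull-push through $\LS_{\check P}$. Thus one predicts, up to questions of completion, that
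\begin{equation}\label{eq:pred}
\Whit(\on{Ind}_P^G(\sC))\approx\Whit(\sC)\underset{\QCoh(\LS_{\check M})}{\otimes}\QCoh(\LS_{\check P}).
\end{equation}

\subsubsection{}
Two cases with $P=B$ motivate Raskin's work on chiral principal series \cite{Ra1}, \cite{Ra2}:
\begin{align}
\Whit(D(\fL G/\fL N))&\approx\QCoh(\LS_{\check B}),\label{eq:ps}\\
\Whit(D(\fL G/\fL N\fL^+T))&\approx\QCoh(\LS_{\check B}\times_{\LS_{\check T}}\mathbb{B}\check T).\label{eq:cps}
\end{align}
The first involves all irregular characters of $\fL T$ at once. The second is asked for over the Ran space.

\subsubsection{}
F\ae rgeman and Hayash \cite{FH} computed the Jacquet functor on the \emph{unramified} Whittaker category. In particular, they showed that it sends the vacuum to the factorization algebra $\Omega=\Omega(\cn_P)$ attached to the Chevalley complex $C^\bullet(\cn_P)$. We show that this one algebra determines $\Whit(\on{Ind}_P^G(\sC))$ for every $\sC$.

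\subsection{Main results}

\subsubsection{}
Representations of $\check P$ are $C^\bullet(\cn_P)$-modules in $\on{Rep}(\check M)$. Following the approach of \cite{CR} to spectral categories, we therefore interpret the right side of \eqref{eq:pred} as factorization modules for $\Omega$; the definition is in \S\ref{ss:omega}. We work on the curve $X=\mathbb{A}^1$.

\begin{thm}\label{t:main}
For every finite set $I$, there is a canonical $\fL M$-equivariant equivalence of categories over $X^I$:
\[
\Phi:\Whit(D(\fL G))^{\fL N_P}\xrightarrow{\ \sim\ }\Omega\FM(\Whit(D(\fL M))).
\]
Its composition with the forgetful functor is $!$-restriction to $\fL M$. It is compatible with restriction to diagonals and with factorization.
\end{thm}

The theorem holds with coefficients in any DG category. Taking invariants gives the following forms of \eqref{eq:pred} and \eqref{eq:cps}.

\begin{cor}\label{c:rodier}
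For every category $\sC$ acted on by $\fL M$, there is an equivalence, functorial in $\sC$:
\[
\Whit(\on{Ind}_P^G(\sC))\simeq\Omega\FM(\Whit(\sC)).
\]
\end{cor}

\begin{cor}\label{c:cps}
Over the Ran space, there is an equivalence
\[
\Whit(D(\fL G))^{\fL N_P\fL^+M}\simeq\Omega\FM(\Whit(D(\Gr_M))).
\]
\end{cor}

\subsubsection{Principal series}
Now let $P=B$, and work at $0\in X$. Let $R$ be a finitely generated commutative $k$-algebra and let $a\in\check{\mathfrak t}\otimes t^{-1}R[t^{-1}]\,dt$. It defines a family $\sigma=d+a$ of $\check T$-local systems and, by class field theory, a family $\chi_\sigma$ of character D-modules on $\fL^+T$. Put
\[
\LS_{\check B,\sigma}:=\LS_{\check B}\times_{\LS_{\check T}}(\on{Spec}R\times\mathbb{B}\check T).
\]
This is an ind-stack. We write $\QCoh^{\mathrm{disc}}(\LS_{\check B,\sigma})$ for the category of discrete modules over its graded pro-algebra of functions, see \S\ref{ss:disc}.

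\begin{thm}\label{t:ps}
There is an $R$-linear equivalence
\[
\Whit(D(\fL G)\otimes R\text{-}\mathrm{mod})^{\fL N\fL^+T,\chi_\sigma}\simeq\QCoh^{\mathrm{disc}}(\LS_{\check B,\sigma}).
\]
If $R=k$, the right side is $\QCoh(\cn^\sigma/\check B^\sigma)$. Here $\cn^\sigma$ is the sum of the root spaces of $\cn$ on which $\sigma$ is trivial, and $\check B^\sigma=\check T\exp(\cn^\sigma)$.
\end{thm}

This is a form of \eqref{eq:ps}. No genericity is assumed: in the family, slopes may jump and residues may cross integers.

\begin{rem}
Two further statements are not proved here. For general $P$, we do not identify factorization modules with sheaves on $\LS_{\check P}$. We also do not compare the structures of factorization module category over $\on{Rep}(\check G)$ on the two sides of Corollary \ref{c:rodier}.
\end{rem}

\subsection{Earlier work}

\subsubsection{}
For $p$-adic groups, an induced representation has the same Whittaker functionals as the inducing one \cite{Ro}, \cite{CS}. Corollary \ref{c:rodier} is the categorical form of this theorem. As in the classical proof, only the open Bruhat cell contributes. The algebra $\Omega$ appears because the loops in that cell form infinitely many strata, which are glued non-trivially.

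\subsubsection{}
At a fixed point, \eqref{eq:cps} follows from the theorem of Arkhipov--Bezrukavnikov \cite{AB} and the comparison of Iwahori and semi-infinite invariants in \cite{Ra2}. Our proof uses neither. Over the Ran space, \cite{Ra2} constructs a functor to factorization modules for the homological Chevalley complex.

A universal tame version of \cite{AB} in the Betti setting is due to Dhillon--Taylor \cite{DT}, and a quantum version, proved with factorization modules, to Yang \cite{Ya}. Campbell--Raskin \cite{CR} treat the semi-infinite category of $\Gr_G$. For families of irregular local systems, the closest results we know are Hilburn--Raskin \cite{HR}, for an abelian group, and Chen--Fu--Gaitsgory--Yang \cite{CFGY}, who show that factorization detects arbitrary loop group actions.

\subsection{Where does the equivalence come from?}

\subsubsection{}
The idea of modeling semi-infinite flags by factorizable sheaves on Zastava spaces goes back to \cite{FM}. Pushing Whittaker sheaves from Zastava spaces to configuration spaces is due to Gaitsgory \cite{Ga}. We use a Zastava space in which the $G$-bundle is defined only \emph{away} from the marked points. It maps to $\fL N^-\backslash\fL G/\fL N_P$ with no choice of level, and its central fibers are points.

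\subsubsection{}
There are three things to prove. First, a Whittaker sheaf can be reassembled from the strata of the open cell. Second, our Zastava space is a transversal slice to each stratum; this is close in spirit to \cite{Dr}. Third, $!$-pushforward from it is defined and commutes with restriction to the strata. The last point is delicate, because families of characters produce non-holonomic D-modules. We handle it with $b$-functions.

\subsection{Organization of the paper}
Section \ref{S:not} fixes notation, and Section \ref{S:geom} introduces the spaces. Sections \ref{S:cell}, \ref{S:slice} and \ref{S:equiv} treat the three points above and prove Theorem \ref{t:main}, with $\Omega$ defined geometrically. In Section \ref{S:dual}, we identify $\Omega$ with the Chevalley complex and prove Theorem \ref{t:ps}. Appendix \ref{S:app} contains the $b$-function argument.

\section{Notation}\label{S:not}

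\subsection{D-modules}

\subsubsection{}
Categories are presentable DG categories over $k$, and $\Hom$ denotes the mapping complex. We fix a category $\sE$ of coefficients. For a prestack $Y$, we write $D(Y)$ for the $!$-version of D-modules \cite{Ra3} with coefficients in $\sE$. Factorization algebras always have coefficients in $\on{Vect}$. Restriction means $!$-restriction.

We use $*$-pushforward and base change for finitely presented schematic maps, and for ind-schematic maps of prestacks locally of finite type. Pushforward is left adjoint to pullback for ind-proper maps and right adjoint for \'etale maps. The partially defined left adjoint of $p^!$ is denoted $p_!$. We identify a locally closed subset with the formal completion along it.

\subsubsection{}
Call a map \emph{acyclic} if pullback along any base change of it is fully faithful. Affine space bundles are acyclic, as are torsors for the pro-unipotent and ind-unipotent groups below. Equivariance for such groups is therefore a property.

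If a pro-unipotent group $K$ acts on $Y$, we write $\Av^K_*$ for the continuous right adjoint to $D(Y/K)\to D(Y)$. Every object is the colimit of its averages over open subgroups $K'\subseteq K$, and $D(Y)=\lim D(Y/K')$ along the averaging functors.

\subsection{Lie theory}

\subsubsection{}
Fix opposite Borel subgroups $B=TN$ and $B^-=TN^-$, and write $N^-=N_P^-N_M^-$. Let $\psi_0:N^-\to\mathbb{G}_a$ be a non-degenerate character.

For each vertex $i$ of the Dynkin diagram outside that of $M$, choose a fundamental weight $\omega_i$. It is a character of $M$. Let $\varpi=\sum\omega_i$, and let $\Delta$ be the regular function on $G$ with $\Delta(umv)=\varpi(m)$ for $u\in N^-_P$, $m\in M$, $v\in N_P$. Then $\{\Delta\neq0\}$ is the open cell $G^\circ=N^-P$.

Let $\Lambda^{\mathrm{pos}}\subseteq\pi_1(M)$ be the monoid spanned by the simple coroots outside $M$. Let $\on{Conf}=\coprod_\theta X^\theta$ be the space of $\Lambda^{\mathrm{pos}}$-valued divisors on $X=\on{Spec}k[t]$.

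\subsection{Loops}

\subsubsection{}
We work over $X^I$; all arguments apply equally over a point of $X^I$. For $\ux\in X^I(R)$, put
\[
f=\prod_{i\in I}(t-x_i),\qquad\oX_R=\on{Spec}R[t,f^{-1}],\qquad O_R=\lim_nR[t]/f^n,\qquad F_R=O_R[f^{-1}].
\]
Then $\fL H(R)=H(F_R)$ and $\fL^+H(R)=H(O_R)$. Congruence subgroups are taken modulo powers of $f$. We use the character $\psi(u)=\on{Res}_\ux\psi_0(u)\,dt$ of $\fL N^-$, and write $\exp$ for the exponential D-module on $\mathbb{G}_a$.

A subscheme of $\fL G$ is \emph{bounded} if it is the preimage of a finite type subscheme of $\fL G/K$ for some congruence subgroup $K$.

\subsubsection{}
The left side of Theorem \ref{t:main} is the full subcategory
\[
\sW\subseteq D(\fL G)
\]
of objects that are $(\fL N^-,\psi)$-equivariant on the left and $\fL N_P$-equivariant on the right. Restriction along $\iota:\fL M\to\fL G$ gives a functor $\iota^!:\sW\to\Whit(D(\fL M))$.

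\section{Zastava spaces on the punctured curve}\label{S:geom}

\subsection{Modifications of $M$-bundles}

\subsubsection{}
An $R$-point of the prestack $\cM_\ux$ consists of $\ux\in X^I(R)$ together with:
\begin{itemize}
\item an $M$-bundle $\cP_M$ on $X_R$, with a trivialization $\ell$ over $O_R$;
\item a trivialization $\beta$ of $\cP_M$ over an open subset $X^\beta\subseteq\oX_R$ which is the non-vanishing locus of a monic polynomial.
\end{itemize}
For a character $\chi$ of $M$, the trivialization $\beta$ gives a map $s_\chi$ from the associated line bundle to $\mathcal{O}$. We impose three conditions. If $\chi$ is a character of $G$, then $s_\chi$ is invertible on $\oX_R$. Each $s_{\omega_i}$ is regular on $\oX_R$. Finally, $X^\beta$ is exactly the locus in $\oX_R$ where $s:=s_\varpi$ is invertible.

The group $\fL M$ acts by regluing along $\ell$. The quotient of $\cM_\ux$ by a congruence subgroup is an ind-scheme of ind-finite type.

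\subsubsection{}
Let $\deg$ be the total order of vanishing of $s$ on $X$, and let $\ord$ be its total order at the points of $\ux$. The function $\deg$ is locally constant, $\ord$ is upper semicontinuous, and $\ord\leq\deg$. The closed locus $\{\ord=\deg\}$ is the locus $X^\beta=\oX$. It identifies with $\fL M$ by $m=\beta\ell^{-1}$, and we denote its inclusion by
\[
i:\fL M\to\cM_\ux.
\]

\subsubsection{}
For $I=\emptyset$ we write $\cM$; the divisor of $\beta$ maps it to $\on{Conf}$. Gluing of bundles defines an associative \'etale map
\[
\on{add}:(\cM\times\cM_\ux)_{\mathrm{disj}}\to\cM_\ux.
\]
The subscript means that the divisor of the first factor lies in the set $X^\beta$ of the second. This map preserves $\ord$ and restricts to an isomorphism
\begin{equation}\label{eq:stratum}
(\cM\times\fL M^{\ord=e})_{\mathrm{disj}}\xrightarrow{\ \sim\ }\cM_\ux^{\ord=e}.
\end{equation}
Indeed, where $\ord$ is constant, the zero scheme of $s$ in $\oX$ has locally constant degree, so it is finite over the base.

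\subsection{The Zastava space}

\subsubsection{}
A point of $\cZ_\ux$ is a point of $\cM_\ux$ together with a $G$-bundle $\cP_G$ on $\oX_R$, trivialized over $X^\beta$, such that:
\begin{itemize}
\item the trivial $N^-$-reduction over $X^\beta$ extends to an $N^-$-reduction over $\oX_R$;
\item the trivial $P$-reduction extends to a $P$-reduction over $\oX_R$, and $\beta$ extends to an isomorphism of $\cP_M$ with its Levi quotient.
\end{itemize}
The projection $\pi:\cZ_\ux\to\cM_\ux$ is $\fL M$-equivariant. It is an isomorphism over $\fL M$, and we write $i$ also for $\fL M\to\cZ_\ux$.

For $I=\emptyset$ we write $\cZ$. This is the open Zastava space, the fiber product of $\Gr_{N^-}$ and $\Gr_P$ over $\Gr_G$. The base change of $\on{add}$ along $\pi$ is the gluing map $(\cZ\times\cZ_\ux)_{\mathrm{disj}}\to\cZ_\ux$.

\subsubsection{}
Since $\oX_R$ is affine, we may trivialize the $N^-$-bundle and split the $P$-bundle over $\oX_R$. These choices form a torsor for an ind-unipotent group, so they define an acyclic map $\tZ_\ux\to\cZ_\ux$.

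Explicitly, $\tZ_\ux$ classifies a point of $\cM_\ux$ with $u\in N^-(X^\beta)$ and $v\in N_P(X^\beta)$ such that $\gamma:=uv\beta$ extends to a trivialization of $\cP_M\times^MG$ over $\oX_R$. Define
\[
g:=\gamma\ell^{-1}:\tZ_\ux\to\fL G,\qquad h:=-\on{Res}_\infty\psi_0(u)\,dt:\tZ_\ux\to\mathbb{G}_a.
\]
By the residue theorem, $(g,h)$ descends to an $\fL M$-equivariant map
\[
r:\cZ_\ux\to\fL N^-\backslash(\fL G\times\mathbb{G}_a)/\fL N_P,
\]
where $\fL N^-$ acts on $\mathbb{G}_a$ through $\psi$. For $\cF\in\sW$, the object $\cF\boxtimes\exp^{-1}$ descends to the target of $r$. We denote its pullback by $r^!\cF$. For $I=\emptyset$, we put $\psi_\cZ:=h^!\exp^{-1}\in D(\cZ)$.

\subsubsection{}
The map $r$ has an intrinsic description. Its first component restricts $\cP_G$, with its two reductions, to $F_R$. A trivialization of the $N^-$-bundle over $F_R$ extends its pushout along $\psi_0$ to a $\mathbb{G}_a$-bundle on $X_R$ trivialized over $X^\beta$. Such a bundle is a principal part, and the second component is its total residue. It follows that, canonically and associatively,
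\begin{equation}\label{eq:radd}
r(\on{add}(z,z'))=h(z)+r(z').
\end{equation}

\subsection{Factorization modules}

\subsubsection{}
Set $\cA\ch\cG:=\on{add}_*((\cA\boxtimes\cG)|_{\mathrm{disj}})$. This makes $D(\cM)$ a monoidal category acting on $D(\cM_\ux)$.

A \emph{factorization algebra} is a cocommutative coalgebra $\cA$, equal to $k$ over the empty divisor, such that $\on{add}^!\cA\to(\cA\boxtimes\cA)|_{\mathrm{disj}}$ is an isomorphism. A \emph{factorization module} is an $\cA$-comodule $\cG$ such that $\on{add}^!\cG\to(\cA\boxtimes\cG)|_{\mathrm{disj}}$ is an isomorphism. Its underlying object is $i^!\cG\in D(\fL M)$. This is the configuration space model of factorization modules, cf. \cite{GL}.

The same definitions apply to $\cZ$ and $\cZ_\ux$. By \eqref{eq:radd}, $\psi_\cZ$ is a factorization algebra, and $r^!\cF$ is a factorization module for it for every $\cF\in\sW$.

\begin{lem}\label{l:fact}
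Let $\cA$ be a factorization algebra on $\cM$ or $\cZ$, and let $\cG$ be a factorization module.
\begin{enumerate}
\item The closed subsets $\{\ord\geq e\}$ give an exhaustive filtration of $\cG$, with graded pieces $\cA\ch i_*(i^!\cG|_{\ord=e})$. It is bounded on one side on each component. In particular, $i^!$ is conservative.
\item The category of factorization modules is the limit over $e$ of the corresponding categories for the open subsets $\{\ord<e\}$.
\item For $\cK\in D(\fL M^{\ord=e})$, the object $\cG'=\cA\ch i_*\cK$ is the unique factorization module with underlying object $\cK$, and
\[
\Hom(\cG,\cG')\xrightarrow{\ \sim\ }\Hom(\cG|_{\deg=e},\cG'|_{\deg=e}).
\]
The left side is computed in modules and the right side in sheaves.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:stratum} and $\ord\leq\deg$. Part (2) holds because the open subsets are exhaustive and $\on{add}$ preserves $\ord$.

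In (3), $\cG'$ is the cofree comodule on $i_*\cK=\cG'|_{\deg=e}$, which gives the formula. It is a factorization module by base change. If $i^!\cG=\cK$, then $\cG|_{\deg=e}=i_*\cK$ by (1). The resulting map $\cG\to\cG'$ is an isomorphism since $i^!$ is conservative.
\end{proof}

\subsubsection{Pushforward}\label{ss:push}
The functor $\pi^!$ is monoidal by base change. Its left adjoint $\pi_!$, which always exists on pro-objects, is therefore oplax monoidal. Wherever it is defined, it carries coalgebras to coalgebras and comodules to comodules.

Moreover, $\pi_!$ commutes with \'etale base change, and with external product by an ind-holonomic object. So it preserves the factorization conditions for modules over an ind-holonomic algebra.

\subsubsection{}\label{ss:omega}
Since $\psi_\cZ$ is ind-holonomic, we obtain a factorization algebra
\[
\Omega:=\pi_!\psi_\cZ\in D(\cM).
\]
It is Whittaker for the action of $N_M^-$ on $\beta$. We identify it with $\Omega(\cn_P)$ in \S\ref{S:vac}. We define
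\[
\sF:=\Omega\FM(\Whit(D(\fL M)))
\]
to be the category of factorization modules $\cG\in D(\cM_\ux)$ for which $i^!\cG$ is Whittaker. By Lemma \ref{l:fact}(1), such a $\cG$ is Whittaker at the moving points too.

For an $\fL M$-category $\sC$, take $\sE=\sC$. Then $\Whit(D(\fL M))^{\fL M}=\Whit(\sC)$, and $\Omega\FM(\Whit(\sC))$ means $\sF^{\fL M}$. The right side of Corollary \ref{c:cps} means $\sF^{\fL^+M}$ for $\sE=\on{Vect}$.

\section{Restriction to the open cell}\label{S:cell}

\subsection{Stratification}

\subsubsection{}
For a point $y$ of $\fL G$, let $\ord(y)\in\mathbb{Z}\cup\{\infty\}$ be the total order of $\Delta(y)$ along $\ux$. This function is invariant under $\fL N^-\times\fL N_P$, and it is compatible with $g:\tZ_\ux\to\fL G$. On a bounded subscheme it is bounded below, and $\{\ord\geq e\}$ is closed and constructible.

Where $\ord$ is finite and constant, $\Delta$ is a unit of $F_R$. Hence
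\[
\coprod_{e\in\mathbb{Z}}\fL G^{\ord=e}=\fL G^\circ=\fL N_P^-\times\fL M\times\fL N_P.
\]
So $\iota^!$ identifies the equivariant objects on the $e$-th stratum with $\Whit(D(\fL M^{\ord=e}))$.

Let $\sW^{\geq e}\subseteq\sW$ consist of the objects supported on $\{\ord\geq e\}$, and let $\sW^{<e}$ consist of the $*$-extensions from $\{\ord<e\}$. Put $\sW^{=e}=\sW^{\geq e}\cap\sW^{<e+1}$.

\subsection{Vanishing near the smaller cells}

\begin{lem}\label{l:van}
Let $Y\subseteq\fL G$ be closed, bounded and stable under a congruence subgroup $K$ on the right. There is an $e$ such that $\Av_*^K(\cF|_Y)=0$ for all $\cF\in\sW^{\geq e}$.
\end{lem}

\begin{proof}
\step{1} Write $\fL N^-=\bigcup_nN_n^-$ and $\fL N_P=\bigcup_nN_n$, where the terms are conjugates of the arc groups by elements $f^\lambda\in\fL T$. Conjugating deep congruence subgroups in the same way, we find open subgroups $K\supseteq K_1\supseteq K_2\supseteq\cdots$ with $K_n$ normalized by $N_n$.

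The group $N^-_n\times N_n$ acts on $\fL G/K_n$. Let $Y_n\subseteq Y$ be the set of $y$ such that $\psi$ is non-trivial on the stabilizer of $yK_n$. This set is constructible and $K_n$-stable. By equivariance, all fibers of $\Av_*^{K_n}\cF$ on $Y_n$ vanish, for every $\cF\in\sW$.

\step{2} We claim that the sets $Y_n$ cover $Y^{\ord=\infty}$. Let $y$ be a geometric point of this locus. At one of the marked points $x$, we have $y=uwp$ with $u\in\fL N^-$ and $p\in\fL P$, where $w\neq1$ is minimal in its coset modulo the Weyl group of $M$.

Choose a simple root $\alpha$ with $w^{-1}\alpha<0$. By minimality, $-w^{-1}\alpha$ is a root of $N_P$. The elements $u\,x_{-\alpha}(c/(t-x))\,u^{-1}$, for scalars $c$, then lie in $\fL N^-\cap y\fL N_Py^{-1}$, and $\psi$ is non-trivial on them. This proves the claim.

\step{3} The constructible topology on $Y$ is compact. Hence $Y^{\ord\geq e}\subseteq Y_1\cup\dots\cup Y_n$ for some $e$ and $n$.

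Stratify $Y/K_1$ compatibly with $Y_1$. Refine the strata outside $Y_1$ at level $K_2$, compatibly with $Y_2$, and continue. We get a finite stratification of $Y$ in which each stratum either misses $Y^{\ord\geq e}$, or is $K_j$-stable and contained in $Y_j$ for some $j$.

For $\cF\in\sW^{\geq e}$, the contribution of a stratum of the first kind is zero. That of a stratum of the second kind is killed by $\Av_*^{K_j}$, hence by $\Av^K_*$.
\end{proof}

\begin{prop}\label{p:complete}
Restriction gives an equivalence $\sW\to\lim_e\sW^{<e}$. In particular, $\iota^!$ is conservative.
\end{prop}

\begin{proof}
We have $D(\fL G)=\lim_{Y,K}D(Y/K)$, and the projections preserve limits. By Lemma \ref{l:van}, each $\cF\in\sW$ is the limit of its images in the categories $\sW^{<e}$.

Conversely, let $\cF_e\in\sW^{<e}$ be a compatible system, and let $\cF$ be its limit in $D(\fL G)$. By the lemma, the image of this tower in each $D(Y/K)$ is eventually constant.

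Equivariance of $\cF$ under $N_n^-\times N_n$ can be checked on the cofinal pairs with $Y$ stable under this group and $K$ normalized by $N_n$. So $\cF\in\sW$. Likewise, the fiber of $\cF\to\cF_e$ is supported on $\{\ord\geq e\}$, as one checks on the cofinal pairs for which $Y^{\ord\geq e}$ is $K$-stable.
\end{proof}

\subsubsection{}
Thus an object of $\sW$ lies in $\sW^{\geq e}$, $\sW^{<e}$ or $\sW^{=e}$ exactly when its image under $\iota^!$ is supported on the corresponding components of $\fL M$. We define $\sF^{\geq e}$, $\sF^{<e}$ and $\sF^{=e}$ by the same condition on $i^!$.

\section{The Zastava space as a transversal slice}\label{S:slice}

\subsection{Statement}

\subsubsection{}
Let $\delta\in D(\fL G)$ be the pushforward of $\omega_{\fL^+G}$; when it appears we take $\sE=\on{Vect}$. Write $\tZ^e_\ux$ for the locus $\deg=e$. It maps to $\fL G^{\ord\leq e}$.

\begin{prop}\label{p:slice}
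Let $\cF'\in\sW^{=e}$, and let either $\cF\in\sW$ or $\cF=\delta$. Then pullback gives an isomorphism
\[
\Hom_{\fL G}(\cF,\cF')\xrightarrow{\ \sim\ }\Hom_{\tZ_\ux^e}(g^!\cF,g^!\cF').
\]
\end{prop}

\subsection{Proof of Proposition \ref{p:slice}}

\subsubsection{Reduction to finite level}
Both sides turn colimits in $\cF$ into limits. So we may assume that $\cF$ is equivariant for a congruence subgroup $K'_M$ of $\fL M$. Averaging, we may assume the same for $\cF'$.

Since $\cF'$ is $*$-extended from $\{\ord\leq e\}$, it suffices to prove the statement over $Y$, where $Y$ is the locus $\ord\leq e$ in a closed bounded subscheme.

We claim that $\cF|_Y$ and $\cF'|_Y$ descend to $Y/K$ for a small congruence subgroup $K$. This is clear for $\delta$. For objects of $\sW$, it can be checked on the finitely many strata of $Y$. On a stratum, $y=umv$ with $u\in\fL N_P^-$, $m\in\fL M$ and $v\in\fL N_P$ all bounded. For $\kappa\in K$, write $v\kappa v^{-1}=\kappa^-\kappa_M\kappa^+$. Then
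\[
y\kappa=(u\cdot m\kappa^-m^{-1})\cdot m\kappa_M\cdot\kappa^+v.
\]
For small $K$ we have $m\kappa^-m^{-1}\in\fL^+N^-$ and $\kappa_M\in K'_M$, which gives the claim. Put $K_M=K\cap\fL M$.

\subsubsection{Finite type charts}
Moving the $N_M^-$-component of $u$ into $\beta$ retracts $\tZ_\ux$ onto the locus $u\in N_P^-$. The retraction preserves $g$ and is acyclic, so we may restrict to this locus. There $uv\beta$ is the Gauss decomposition of $\gamma$.

Fix a central cocharacter $\nu$ of $M$ that is positive on the roots of $N_P$. For $n\geq1$, let $\widetilde S_n\subseteq\tZ_\ux^e$ be defined by the following conditions: $u\in N_P^-$, $g\in Y$, and $\on{Ad}_{t^{n\nu}}u$ and $\on{Ad}_{t^{-n\nu}}v$ are regular at $\infty$. These exhaust the preimage of $Y$. Put
\[
p:S_n:=\widetilde S_n/K_M\to Y/K.
\]

The space $S_n$ is of finite type. Indeed, $\gamma^{\pm1}$ have bounded poles along $\ux$. So for a fixed $c$, the section $f^cs$ cuts out a divisor $D$ of degree $e+c|I|$. The entries of $\beta^{\pm1}$, $u$ and $v$ are polynomials in those of $\gamma^{\pm1}$ and in $s^{-1}$, so their poles on $X$ are bounded by a fixed multiple of $D+\ux$. Thus $(\cP_M,\beta)$ lies in a finite type part of the Beilinson--Drinfeld Grassmannian, which does not depend on $n$. The functions $u$ and $v$ have bounded poles on $\mathbb{P}^1$, and the remaining conditions are locally closed.

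It now suffices to show that $\Hom(\cF,\cF')\to\Hom(p^!\cF,p^!\cF')$ is an isomorphism for $n\gg0$.

\subsubsection{The charts along the stratum}
Let $Y^\wedge$ be the formal completion of $Y$ along $\{\ord=e\}$, and let $\widetilde S_n^\wedge$ and $S_n^\wedge$ be its preimages. On them $\ord=\deg$. So a point of $\widetilde S_n^\wedge$ is a triple
\[
u\in N_P^-(\oX_R),\qquad v\in N_P(\oX_R),\qquad m\in M(F_R),
\]
satisfying the bounds at $\infty$ and with $uvm\in Y$.

Let $H^+=K\cap\fL N_P$. Let $H^-\subseteq\fL N_P^-$ be a congruence subgroup acting trivially on $Y/K$ from the left. We claim that for $n\gg0$ the map
\begin{equation}\label{eq:act}
H^-\times\widetilde S^\wedge_n\times H^+\to Y^\wedge,\qquad(\kappa^-,(u,v,m),\kappa^+)\mapsto\kappa^-uvm\kappa^+
\end{equation}
is an iterated affine space bundle.

Write an $R$-point of $Y^\wedge$ as $u_0v_0m$ with $u_0\in\fL N_P^-$ and $v_0\in\fL N_P$. The fiber of \eqref{eq:act} is the space of factorizations
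\[
u_0=\kappa^-u,\qquad v_0=v\cdot m\kappa^+m^{-1}.
\]
Let $\cP_M$ be the bundle on $\mathbb{P}^1_R$ glued from $m$, and let $K$ have level $f^b$. The factorizations of $v_0$ are the sections of a torsor for a unipotent group scheme on $\mathbb{P}^1_R$. This group scheme has a filtration with quotients
\[
(\mathfrak n_{P,j})_{\cP_M}(nj\cdot\infty-b\cdot\ux),\qquad j\geq1,
\]
where $\mathfrak n_{P,j}$ is the $j$-th weight space of $\nu$.

The pole estimate above applies to $m$, with $D$ cut out by $f^c\varpi(m)$. So $\cP_M$ belongs to a bounded family independent of $R$ and $n$. By Serre vanishing, these vector bundles have no $H^1$ for $n\gg0$, uniformly. The space of sections is then an iterated affine space bundle. The same argument, without the twist by $\cP_M$, applies to $u_0$. This proves the claim.

\subsubsection{Conclusion}
The composite of \eqref{eq:act} with $Y^\wedge\to Y^\wedge/K$ is formally smooth and acyclic. It factors through the projection to $S_n^\wedge$, which is acyclic and surjective on $R$-points. Hence $S_n^\wedge\to Y^\wedge/K$ is formally smooth and acyclic.

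Since $S_n$ is of finite type, $p$ is smooth on an open neighborhood of $S^\wedge_n$. We may shrink $S_n$ to this neighborhood, because $p^!\cF'$ is supported on $S_n^\wedge$. Then
\[
\Hom(p^!\cF,p^!\cF')=\Hom(\cF,p_*p^*\cF').
\]
Finally, $p_*p^*\cF'=\cF'$ by base change and acyclicity over the stratum. \qed

\section{The equivalence}\label{S:equiv}

\subsection{Existence of the pushforward}

\begin{prop}\label{p:push}
Let $\cG\in D(\cZ_\ux)$ be a factorization module for $\psi_\cZ$. Then $\pi_!\cG$ is defined, and the natural map $i^!\cG\to i^!\pi_!\cG$ is an isomorphism.
\end{prop}

\begin{proof}
\step{1} Both assertions make sense for any sheaf on $\cZ_\ux$, and they are stable under colimits and direct summands. By Lemma \ref{l:fact}(1), we may take $\cG=\psi_\cZ|_{X^\theta}\ch i_*\cK$. The case $\theta=0$ is clear. For $\theta\neq0$, we must show that $\pi_!\cG$ is defined and is killed by $i^!$.

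We may assume that $\cK$ comes from a coherent complex on a reduced closed subscheme $Q\subseteq\fL M/K_M$ of finite type, tensored with an object of $\sE$. Since $\pi^!$ commutes with averaging, we may divide all spaces by $K_M$.

For $c\geq0$, let $\cZ_c\subseteq\cZ$ be the closed locus where the trivializations of $\cP_G$ and $\cP_M$ have poles bounded by $c\cdot\on{div}(s)$, in a fixed faithful representation of $G$ with trivial determinant. These loci are of finite type over each $X^\theta$, they factorize, and they exhaust $\cZ$.

Let $X^J\to X^\theta$ be the finite cover that orders the points $t_j$ of the divisor, and let $Z_J$ be the reduced pullback of $\cZ_c$. The restriction of $\psi_\cZ$ to $\cZ_c$ is a summand of its pull-push through $Z_J$. So we may assume that $\cG$ is the $*$-pushforward of $\psi_\cZ\boxtimes\cK$ from
\[
V:=(Z_J\times Q)_{\mathrm{disj}}.
\]

\step{2} We now compactify. Consider the ind-scheme classifying $(t_j)$, $\ux$, a $G$-bundle and an $M$-bundle on $X$ trivialized away from $\{t_j\}\cup\ux$, and a $K_M$-level structure. Embed $V$ in it by leaving the $G$-bundle unmodified at $\ux$. Let $Y'$ be the reduced closure of $V$. It is of finite type, since all poles are bounded.

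By density, the divisor of $\beta$ on $\oX_{Y'}$ is still the one given by the $t_j$. For the same reason, the Pl\"ucker maps of the two generic reductions of $\cP_G$ are regular on $\oX_{Y'}$. The resulting map $Y'\to\cM_\ux/K_M$ is proper: $\Gr_G$ is ind-proper, and the $t_j$ lie on a divisor that is finite over the base.

Put $a_j=f(t_j)$. Let $\partial_j\subseteq\{a_j\neq0\}$ be the closed subset where one of the two reductions degenerates at $t_j$. Let $Y=Y_J$ be the blow-up of $Y'$ along the product of the ideals of the closures of the $\partial_j$, and let $E_j\subseteq Y$ be the resulting Cartier divisors. Denote by $\overline\pi:Y\to\cM_\ux/K_M$ the projection.

The open subset $Y^\circ=\{\prod a_j\neq0\}$ is $(\overline Z_J\times Q)_{\mathrm{disj}}$, where $\overline Z_J$ is obtained from $Z_J$ by the same closure and blow-up. In it, $V$ is the complement of the $E_j$. Let $\overline\psi_J$ be the $!$-extension of $\psi_\cZ$ to $\overline Z_J$. Let $\overline\cF=\overline\cF_J$ be the $*$-extension of $\overline\psi_J\boxtimes\cK$ from $Y^\circ$ to $Y$.

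\step{3} Let $Y^\flat\subseteq Y$ be the subfunctor of maps whose image misses every $E_j\cap\{a_j\neq0\}$. On $Y^\flat$ both reductions are non-degenerate over $\oX$. Restricting $\cP_G$ to $\oX$ therefore gives a map
\[
q:Y^\flat\to\cZ_\ux/K_M.
\]
This map is ind-proper. Indeed, its fiber over an $R$-point is the subfunctor of the fiber of $\overline\pi$ where a given generic isomorphism of $G$-bundles is regular on $\oX$. This says that finitely many principal parts are killed by a power of $f$, which is an ind-closed condition.

We have $\cG=q_*(\overline\cF|_{Y^\flat})$, since both are $*$-pushforwards from $V$. Hence, for any $\cN$,
\begin{equation}\label{eq:flat}
\Hom(\cG,\pi^!\cN)=\Hom_{Y^\flat}(\overline\cF,\overline\pi^!\cN).
\end{equation}

\step{4} Let $y\in Y$. Put $J_1=\{j:a_j(y)\neq0\}$ and $J_2=J\setminus J_1$. Near $y$, the points indexed by $J_1$ are disjoint from $\ux$ and from the points indexed by $J_2$.

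Closures and the blow-ups above are compatible with products. So factorization identifies a neighborhood of $y$ with an open subset of $\overline Z_{J_1}\times Y_{J_2}$, and identifies $\overline\cF$ with $\overline\psi_{J_1}\boxtimes\overline\cF_{J_2}$. For $j\in J_1$, the divisor $E_j$ comes from the first factor. For $j\in J_2$, both $a_j$ and $E_j$ come from the second.

These are the hypotheses of Proposition \ref{p:app}. Therefore \eqref{eq:flat} equals
\[
\Hom_Y(\overline\cF,\overline\pi^!\cN)=\Hom(\overline\pi_*\overline\cF,\cN).
\]
So $\pi_!\cG=\overline\pi_*\overline\cF$. This is a $*$-pushforward from $Y^\circ$, whose image misses $\fL M/K_M$ because $\theta\neq0$. Hence it is killed by $i^!$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\subsubsection{The functor}
By Proposition \ref{p:push} and \S\ref{ss:push}, we have a continuous functor
\[
\Phi:=\pi_!\circ r^!:\sW\to\sF,\qquad i^!\circ\Phi\simeq\iota^!.
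\]
It preserves the subcategories indexed by $\geq e$ and by $<e$, so it commutes with the corresponding truncations. By Lemma \ref{l:fact}(3), it induces an equivalence $\sW^{=e}\simeq\sF^{=e}$, as both are $\Whit(D(\fL M^{\ord=e}))$.

\subsubsection{Maps to a stratum}
Let $\cF\in\sW$ and $\cF'\in\sW^{=e}$. On the locus $\deg=e$, both $r^!\cF'$ and $\pi^!\Phi(\cF')$ equal $i_*\iota^!\cF'$, and the unit map between them is an isomorphism. Therefore
\begin{align*}
\Hom(\cF,\cF')&\simeq\Hom_{\deg=e}(r^!\cF,r^!\cF')\\
&\simeq\Hom_{\deg=e}(\Phi\cF,\Phi\cF')\simeq\Hom_\sF(\Phi\cF,\Phi\cF').
\end{align*}
The first isomorphism is Proposition \ref{p:slice}, together with acyclicity of $\tZ_\ux\to\cZ_\ux$ and invertibility of $h^!\exp$. The second is adjunction, and the third is Lemma \ref{l:fact}(3). The composite is the map induced by $\Phi$.

\subsubsection{D\'evissage}
Every object of $\sW^{<e}$ is a colimit of objects of the categories $\sW^{<e}\cap\sW^{\geq e'}$. A map from such an object to $\cF'\in\sW^{<e}$ only sees the truncation of $\cF'$ to $\sW^{\geq e'}$, which is a finite extension of objects on single strata. So $\Phi$ is fully faithful on $\sW^{<e}$.

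Its image contains generators of $\sF^{<e}$, so $\sW^{<e}\simeq\sF^{<e}$. By Proposition \ref{p:complete} and Lemma \ref{l:fact}(2), $\Phi$ is an equivalence.

\subsubsection{Compatibilities}
Consider the category of triples $(\cF,\cG,\phi)$, where $\cF\in\sW$, $\cG\in\sF$, and $\phi:r^!\cF\to\pi^!\cG$ is a map of $\pi^!\Omega$-comodules with $i^!\phi$ invertible. By adjunction and conservativity of $i^!$, such a $\phi$ is the same as an isomorphism $\Phi\cF\simeq\cG$. Hence the projections from this category to $\sW$ and to $\sF$ are equivalences.

The definition of a triple involves only $!$-pullbacks along $\fL M$-equivariant maps. So the category of triples carries an action of $\fL M$ for which both projections are equivariant. For the same reason, triples are functorial in $\sE$, and they are preserved by pullback to diagonals and by pullback along the gluing maps for disjoint sets of marked points.

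This completes the proof of Theorem \ref{t:main}. Corollaries \ref{c:rodier} and \ref{c:cps} follow by taking invariants, as in \S\ref{ss:omega}. \qed

\section{Langlands duality}\label{S:dual}

\subsection{The vacuum module}\label{S:vac}

\subsubsection{}
Let $\psi_G\in\Whit(D(\Gr_G))$ be the vacuum object, and let $\mathbf{j}_!$ be the $!$-extension of the dualizing sheaf of the $\fL N_P$-orbit of the origin in $\Gr_G$. The Jacquet functor $\on{Jac}_!$ of \cite{FH} is the integral transform from $\Gr_G$ to $\Gr_M$ with kernel $(y,m)\mapsto\mathbf{j}_!(m^{-1}y)$.

We use the following result of \cite[\S1.4]{FH}, which is our only input from Langlands duality: under the Casselman--Shalika equivalence for $M$, the factorization algebra $\on{Jac}_!(\psi_G)$ is $\Omega(\cn_P)$. We absorb the Cartan involution and the standard cohomological shift into that equivalence.

\subsubsection{}
Define $\cZ_\ux^{\mathrm{vac}}$ like $\cZ_\ux$, but with $\cP_G$ and its two reductions defined on all of $X$. Let $\Omega_\ux\in\sF$ be the $!$-pushforward of $h^!\exp^{-1}$ along $\cZ_\ux^{\mathrm{vac}}\to\cM_\ux$. It is obtained from $\Omega$ by Whittaker averaging for $M$ at $\ux$, that is, by inserting the unit. So $\Omega_\ux$ is the vacuum module, and the objects $i^!\Omega_\ux$ are the algebra $\Omega$ viewed over the Ran space.

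\begin{prop}\label{p:vac}
There is a canonical isomorphism $i^!\Omega_\ux\simeq\on{Jac}_!(\psi_G)$. Hence $\Omega\simeq\Omega(\cn_P)$.
\end{prop}

\begin{proof}
\step{1} View $\mathbf{j}_!$ on $\fL^+G\backslash\fL G$ by inversion, and put $\mathbf{1}:=\psi_G\star\mathbf{j}_!\in\sW$. By base change, $\iota^!\mathbf{1}=\on{Jac}_!(\psi_G)$.

The convolution map is ind-proper, and both factors are $!$-extensions. So $\mathbf{1}$ is the $!$-pushforward of $\psi^!\exp$ from
\[
\fL N^-\overset{\fL^+N^-}{\times}\fL^+G\overset{\fL^+N_P}{\times}\fL N_P.
\]
It follows that $\Hom(\mathbf{1},\cF)=\Hom(\delta,\cF)$ for $\cF\in\sW$.

\step{2} The restriction of $r$ to $\cZ_\ux^{\mathrm{vac}}$ factors through $\fL^+N^-\backslash\fL^+G/\fL^+N_P\times\mathbb{G}_a$. So a map $\delta\to\cF$ pulls back to a map of factorization modules $h^!\exp^{-1}\to r^!\cF$ on $\cZ_\ux^{\mathrm{vac}}$. By adjunction, we get a natural map
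\begin{equation}\label{eq:vac}
\Hom(\delta,\cF)\to\Hom_\sF(\Omega_\ux,\Phi\cF).
\end{equation}

For $\cF\in\sW^{=e}$, this is an isomorphism by Proposition \ref{p:slice} and Lemma \ref{l:fact}(3), since $g^{-1}(\fL^+G)\to\cZ_\ux^{\mathrm{vac}}$ is acyclic. For $\cF\in\sW^{<0}$, both sides vanish. Both sides preserve limits, so \eqref{eq:vac} is always an isomorphism by Proposition \ref{p:complete}.

Thus $\Phi(\mathbf{1})\simeq\Omega_\ux$, and we apply $i^!$. The isomorphism is induced by the factorizable map $\delta\to\mathbf{1}$, so it respects factorization.
\end{proof}

\subsection{Local systems for the dual Borel}

\subsubsection{}\label{ss:disc}
We return to the setting of Theorem \ref{t:ps}, so $P=B$ and $\ux=0$. The de Rham complex of $\cn_\sigma$ is a sheaf of $R$-linear DG Lie algebras on $\mathbb{G}_m$. Call a \emph{lattice} any DG Lie subalgebra on $X$ of the form
\[
L=\bigoplus_\alpha\cn_\alpha\otimes R\otimes\big[t^{-n_\alpha}\mathcal{O}\to t^{-n'_\alpha}\mathcal{O}\,dt\big].
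\]
Lattices form a filtered exhaustive system. For instance, one may take $n_\alpha=n\on{ht}(\alpha)$ and $n'_\alpha=n_\alpha+c$, where $c\geq1$ bounds the pole order of $a$.

Let $\widehat L$ be the completion at $0$. The fiber of $\LS_{\check B}\to\LS_{\check T}$ over $\sigma$ is the colimit of the stacks $(a+\widehat L^1)/\exp(\widehat L^0)$, and $\LS_{\check B,\sigma}$ is its quotient by $\check T$. The derived algebra of functions on the $L$-th stack is the continuous Chevalley complex $A_L=C^\bullet(\widehat L)$. It is graded by the weights of $\check T$, which we normalize to lie in $\Lambda^{\mathrm{pos}}$.

For a finite interval $w\subseteq\mathbb{Z}$, let $A_L\text{-}\mathrm{mod}^w$ be the category of graded modules whose weights $\lambda$ satisfy $\langle\varpi,\lambda\rangle\in w$. Define
\[
\QCoh^{\mathrm{disc}}(\LS_{\check B,\sigma}):=\lim_w\ \colim_L\ A_L\text{-}\mathrm{mod}^w.
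\]
The colimit is along restriction of scalars, and the limit is along truncation of weights.

\subsubsection{}\label{ss:comm}
We recall the commutative factorization construction, see \cite[\S3.4]{BD} and \cite[App.~C]{GLC2}. Let $\cA$ be a $\Lambda^{\mathrm{pos}}$-graded commutative algebra in D-modules on $X$, with $\cA^0$ the unit. It defines a factorization algebra $\on{Fact}(\cA)$ on $\on{Conf}$, which is also a commutative algebra for convolution $\star$. If $\cA=\on{Sym}(\mathfrak c)$, then $\on{Fact}(\cA)=\on{Sym}^\star(\mathfrak c)$.

A graded module $\cN$ over the fiber $\cA_0$ defines a factorization module $\on{Fact}(\cA)\star_{\cA_0}\cN$ at $0$, with underlying object $\cN$.

\begin{proof}[Proof of Theorem \ref{t:ps}]
\step{1} Apply Theorem \ref{t:main} with $\sE=R\text{-}\mathrm{mod}$, and take $(\fL^+T,\chi_\sigma)$-invariants.

Monic rational functions trivialize the bundles $\cP_T$. So $\cM_\ux$ is the product of $\fL^+T$ with the space of divisors that are effective away from $0$. In these coordinates, adding the divisor $\lambda\cdot x$ translates $\fL^+T$ by $(t-x)^{-\lambda}$. The pullback of $\chi_\sigma$ along $x\mapsto(t-x)^\lambda$ is the local system $\lambda(\sigma)^{\pm1}$ on $\mathbb{G}_m$, because $\on{Res}_{t=0}\,a/(t-x)$ is minus the coefficient of $dt$ in $a$ at $x$. We normalize the sign of class field theory so that the twist of $C^\bullet(\cn)$ by these local systems is $C^\bullet(\cn_\sigma)$.

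By Proposition \ref{p:vac}, the left side of the theorem is then the category $\sF_\sigma$ of factorization modules at $0$ for $\on{Fact}(C^\bullet(\cn_\sigma))$. Lemma \ref{l:fact} applies to it, and $\sF_\sigma=\lim_w\sF_\sigma^w$, where $\sF^w_\sigma$ consists of the modules whose underlying object has $\ord\in w$.

\step{2} Let $\mathfrak c_L$ be the complex of differential operators from $L$ to $\mathcal{O}\otimes R$. It is a Lie coalgebra in D-modules, with terms finite free over $D_X\otimes R$. Its Chevalley algebra $\cA_L$ has fiber $A_L$ at $0$, and restricts to $C^\bullet(\cn_\sigma)$ on $\mathbb{G}_m$.

By \S\ref{ss:comm}, we obtain compatible functors $U_L:A_L\text{-}\mathrm{mod}^w\to\sF_\sigma^w$ preserving underlying objects. They give
\[
U:\colim_LA_L\text{-}\mathrm{mod}^w\to\sF_\sigma^w.
\]
The identity functor of $A_L\text{-}\mathrm{mod}^w$ has a finite filtration by weights, whose graded pieces factor through the underlying object. This filtration is compatible with changing $L$, so it passes to the colimit. Hence $U$ is conservative.

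\step{3} It remains to show that the counit $\colim_LU_LU_L^R(\cG)\to\cG$ is an isomorphism. On underlying objects in weight $\lambda$, this is the map
\[
\colim_L\Hom(\on{Fact}(\cA_L)\langle\lambda\rangle,\cG)\to(i^!\cG)^\lambda,
\]
where $\langle\lambda\rangle$ is translation by $\lambda\cdot0$. Since $w$ is finite, we may assume that $\cG$ lies on a single stratum. By Lemma \ref{l:fact}(3), we must then show that for $\theta\neq0$ and any complex $\cK$ of $R$-modules,
\[
\colim_L\Hom_{X^\theta}(\on{Fact}(\cA_L)|_{X^\theta},\delta_{\theta\cdot0}\otimes\cK)=0.
\]

The first argument has a finite filtration, functorial in $L$, whose graded pieces are summands of positive convolution powers of $\mathfrak c_L[-1]$. These are compact objects. By the K\"unneth formula, we are reduced to the vanishing of
\[
\colim_L\Hom(\mathfrak c_L,\delta_0\otimes R)=\colim_LL\otimes_{\mathcal{O}}\delta_0.
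\]
This holds because $t$ acts invertibly on the terms of $\colim L$. So $U$ is an equivalence, and we pass to the limit over $w$.

\step{4} Let $R=k$. Let $c_\alpha$ be the maximum of $1$ and the pole order of $\alpha(a)$. For $n\gg0$, the choice $n_\alpha=n\on{ht}(\alpha)^2$, $n_\alpha'=n_\alpha+c_\alpha$ defines a cofinal family of lattices.

For these lattices, horizontal sections give a quasi-isomorphism of DG Lie algebras $\cn^\sigma\otimes(k\oplus k\,dt/t)\to\widehat L$. So the system $A_L$ is constant, equal to the algebra of functions on $\cn^\sigma/\exp(\cn^\sigma)$. Its graded modules form $\QCoh(\cn^\sigma/\check B^\sigma)$, because this category is compactly generated by the line bundles $\mathcal{O}(\lambda)$.
\end{proof}

\appendix

\section{D-modules on constructible subsets}\label{S:app}

We prove the result used in Proposition \ref{p:push}. The method is that of the $V$-filtration \cite{Ka}.

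\subsection{Specializability}

\subsubsection{}
Let $A$ be smooth and affine, and let $y$ be the coordinate on $\mathbb{A}^1$. Let $D'\subseteq D_{A\times\mathbb{A}^1}$ be the subring generated by $D_A$, $y$ and $\vartheta=y\partial_y$. It is noetherian of finite global dimension. The element $y$ is normal in $D'$, and $\vartheta$ is central in $D'/yD'$.

A D-module $\cN$ on $A\times\mathbb{G}_m$ is \emph{specializable} if, for every finitely generated $D'$-submodule $\Lambda\subseteq\cN$, there is a non-zero polynomial $b$ over $k$ with
\begin{equation}\label{eq:b}
b(\vartheta)\Lambda\subseteq y\Lambda.
\end{equation}

\subsubsection{}\label{ss:spec}
By the Artin--Rees lemma, the existence of $b$ passes to submodules of $\Lambda$. The condition is local, and it is unchanged by closed embeddings of $A$ and by multiplying $y$ by a unit. So it makes sense along a function on any scheme of finite type. For a bounded complex, we impose it on the cohomology modules.

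Holonomic modules are specializable, by the existence of Bernstein polynomials. Hence so is $\cN_1\boxtimes\cN_2$ along a function on the first factor, when $\cN_1$ is holonomic and $\cN_2$ is arbitrary.

\subsection{One divisor}

\subsubsection{}\label{ss:models}
Let $Y$ be an affine scheme of finite type with functions $a$ and $y$. Let $Y^\flat$ be the subfunctor of maps missing $\{y=0,\ a\neq0\}$. Then
\[
Y^\flat=\colim_nY_n,\qquad Y_n=\{yz=a^n\}\subseteq Y\times\mathbb{A}^1,
\]
with transition maps $z\mapsto az$. Indeed, a map factors through $Y^\flat$ exactly when $a$ is nilpotent modulo $y$, and $y(z-z')=0$ implies $a^n(z-z')=0$.

\begin{lem}\label{l:one}
Let $\cN$ be a bounded complex on $\{ay\neq0\}$, specializable along $y$ on $\{a\neq0\}$. Then its $!$-extension to $\{a\neq0\}$ is defined. Let $\overline\cN$ be the $*$-extension of the latter to $Y$. For all $\cK\in D(Y)$, restriction gives an isomorphism
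\[
\Hom_Y(\overline\cN,\cK)\xrightarrow{\ \sim\ }\Hom_{Y^\flat}(\overline\cN,\cK).
\]
The same holds after tensoring $\cN$ with an object of $\sE$.
\end{lem}

\begin{proof}
\step{1} We begin with an orthogonality statement. Let $\Lambda$ be a finitely generated $D'$-module without $y$-torsion. Suppose it satisfies \eqref{eq:b}, where $b$ has no negative integer root. We claim that $D\otimes^L_{D'}\Lambda$ is left orthogonal to all complexes supported on $\{y=0\}$.

This object is compact, so we may test against a single module $\cK_0[\partial_y]$. Compactness also extends the claim to coefficients in $\sE$. The module $\cK_0[\partial_y]$ has an exhaustive filtration by $D'$-submodules, whose quotients $Q$ are killed by $y$ and have $\vartheta$ acting by a negative integer. For such a quotient,
\[
\Hom_{D'}(\Lambda,Q)=\Hom_{D'/y}(\Lambda/y\Lambda,Q)=0,
\]
since the central element $b(\vartheta)$ kills $\Lambda/y\Lambda$ and is invertible on $Q$. This proves the claim.

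\step{2} By a closed embedding, we may take $Y=A\times\mathbb{A}^1_y$, where $A$ is an affine space with $a$ as a coordinate. Put $A^\circ=\{a\neq0\}$, and let $D'_\circ\subseteq D_\circ$ be the above rings for $A^\circ$.

The lemma is stable under cones and filtered colimits. So we may assume that $\cN=\Lambda[y^{-1}]$, where $\Lambda$ is a finitely generated $D'_\circ$-module satisfying \eqref{eq:b}. Replacing $\Lambda$ by $y^c\Lambda$ adds $c$ to the roots of $b$, so we may assume that no root is a negative integer. By Step 1, $D_\circ\otimes^L_{D'_\circ}\Lambda$ is the $!$-extension of $\cN$.

\step{3} Let $\overline Y_n=\{yz_1=a^nz_0\}\subseteq Y\times\mathbb{P}^1$. The projection $p:\overline Y_n\to Y$ is proper, and it is an isomorphism over $\{a\neq0\}$. Hence
\[
\Hom_Y(\overline\cN,\cK)=\Hom_{\overline Y_n}(p^!\overline\cN,p^!\cK).
\]
The complement of $Y_n$ in $\overline Y_n$ is the divisor $\{w=0\}$ in the chart $A\times\mathbb{A}^1_w$, where $y=wa^n$. By \S\ref{ss:models}, it suffices to show that for $n\gg0$ the object $p^!\overline\cN$ is left orthogonal to complexes supported on $\{w=0\}$.

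Let $D'_n\subseteq D_n$ be the rings attached to this chart. Then $w\partial_w=\vartheta$ and $D'_n[a^{-1}]=D'_\circ$. On the chart, we therefore have $p^!\overline\cN=D_n\otimes^L_{D_n'}\Lambda$.

\step{4} Let $D''\subseteq D'_\circ$ be generated by $\mathcal{O}(A)$, $y$, $\vartheta$, $a\partial_a$ (taken at fixed $y$), and the derivatives in the other coordinates of $A$. This ring is stable under conjugation by $a$, and $D''[a^{-1}]=D'_\circ$. It lies in every $D'_n$, because $a\partial_a$ becomes $a\partial_a-n\vartheta$ in the chart.

Choose generators $e_i$ of $\Lambda$. For some $n_0$, we can write
\[
b(\vartheta)e_i=ya^{-n_0}\sum_jP_{ij}e_j,\qquad P_{ij}\in D''.
\]
For $n\geq n_0$ and every $c\geq0$, we get
\[
b(\vartheta)\,a^{-c}e_i=w\,a^{n-n_0}\sum_j(a^{-c}P_{ij}a^c)\,a^{-c}e_j.
\]
So the finitely generated module $\Lambda_c=\sum_iD'_na^{-c}e_i$ satisfies $b(\vartheta)\Lambda_c\subseteq w\Lambda_c$. Since $\Lambda=\bigcup_c\Lambda_c$, Step 1 gives the required orthogonality.
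\end{proof}

\subsection{Several divisors}

\subsubsection{}
Let $Y$ be a separated scheme of finite type with finitely many functions $a_j$ and effective Cartier divisors $E_j$. Let $Y^\flat$ be the subfunctor of maps missing every $E_j\cap\{a_j\neq0\}$. Let $\overline\cF$ be a bounded complex, $*$-extended from $\{\prod a_j\neq0\}$, possibly tensored with an object of $\sE$.

\begin{prop}\label{p:app}
Suppose that each point $y\in Y$ has a neighborhood that is open in a product $Y'\times Y''$, on which $\overline\cF=\cF'\boxtimes\cF''$ with $\cF'$ holonomic, and such that:
\begin{itemize}
\item if $a_j(y)\neq0$, then $E_j$ comes from $Y'$, and $\cF'$ is $!$-extended from its complement;
\item if $a_j(y)=0$, then $a_j$ and $E_j$ come from $Y''$.
\end{itemize}
Then $\Hom_Y(\overline\cF,\cK)\to\Hom_{Y^\flat}(\overline\cF,\cK)$ is an isomorphism for all $\cK\in D(Y)$.
\end{prop}

\begin{proof}
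Write $Y^\flat=\bigcap_jY_j^\flat$. By \S\ref{ss:models}, $Y^\flat_j=\colim_nY_{j,n}$, where $Y_{j,n}$ classifies sections of $\mathcal{O}(-E_j)$ mapping to $a_j^n$. We impose the conditions one at a time and commute limits. It then suffices to fix $j$ and a fiber product $S$ over $Y$ of schemes $Y_{j',n}$ with $j'\neq j$, and to show that
\[
\Hom_S(\overline\cF,\cK)\xrightarrow{\ \sim\ }\Hom_{S\times_YY_j^\flat}(\overline\cF,\cK).
\]

Consider a small neighborhood of a point $y$ with $a_j(y)\neq0$. If $a_{j'}(y)\neq0$, then $Y_{j',n}$ is the open complement of $E_{j'}$ there. Otherwise, it is pulled back from $Y''$. So over this neighborhood, $S$ is open in a product $Y'\times S''$, and $\overline\cF|_S$ is the external product of $\cF'$ with a bounded complex.

Hence, on $S\cap\{a_j\neq0\}$, the object $\overline\cF|_S$ is $!$-extended from the complement of $E_j$, and it is specializable along $E_j$ by \S\ref{ss:spec}. It is also $*$-extended from $\{a_j\neq0\}$, by base change. The statement is Zariski local on $S$, so it follows from Lemma \ref{l:one}.
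\end{proof}

\end{document}
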